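# Localization for quasi-periodic block Jacobi operators: optimal exceptional sets and exponential dynamical decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han and Schlag proved Anderson localization for analytic quasi-periodic block Jacobi operators for almost every frequency in $\mathbb T^b$, assuming invertible hopping and uniformly positive Lyapunov exponents. We show that the exceptional frequencies have Hausdorff dimension at most $b-1$. We allow singular hopping and require positivity only at the energy and frequency considered. Outside a set of the same dimension, the phase-averaged eigenfunction correlator decays exponentially if $b=1$ and stretched-exponentially if $b\ge2$. Finally, for every Diophantine frequency in $\mathbb T$ we construct an operator that satisfies the Han–Schlag hypotheses and has no eigenvalue at any phase. Hence the bound $b-1$ is optimal even among Diophantine frequencies.

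## 1. Introduction

Let $B,V:\mathbb T^b\to\mathrm{Mat}(d,\mathbb C)$ be real-analytic, with $V=V^*$ and $\det B\not\equiv0$. Write $B_n=B(\theta+n\omega)$ and $V_n=V(\theta+n\omega)$. On $\ell^2(\mathbb Z,\mathbb C^d)$ consider
$$(H_{\omega,\theta}u)_n=B_{n+1}u_{n+1}+B_n^*u_{n-1}+V_nu_n .$$
For real $E$, the transfer matrix
$$M(x)=\begin{pmatrix}(E-V(x))B(x)^{-1}&-B(x)^*\\ B(x)^{-1}&0\end{pmatrix}$$
is defined almost everywhere and is complex symplectic. Put $M_N(x)=M(x+(N-1)\omega)\cdots M(x)$ and
$$L^k_N=\frac1N\int\log\|\wedge^kM_N\|\,dx,\qquad L^k=\inf_NL^k_N,\qquad L_d=L^d-L^{d-1}.$$
Thus $L_d(\omega,E)$ is the smallest nonnegative Lyapunov exponent. Let $\Sigma_+(\omega)=\{E:L_d(\omega,E)>0\}$.

We call $H_{\omega,\theta}$ *localized* if every polynomially bounded solution of $H_{\omega,\theta}u=Eu$ with $E\in\Sigma_+(\omega)$ satisfies
$$\limsup_{|n|\to\infty}|n|^{-1}\log|u_n|\le-L_d(\omega,E).$$
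By Shnol's theorem, the spectral measures are carried by the energies admitting a nonzero polynomially bounded solution. A localized operator therefore has pure point spectrum in $\Sigma_+(\omega)$, with exponentially decaying eigenfunctions.

For compact $\mathcal K\subset\mathbb R$, the eigenfunction correlator is
$$Q_{\mathcal K}(\theta,n)=\sup_{f\text{ Borel},\ |f|\le1}\big\|1_{\{n\}}\,(f1_{\mathcal K})(H_{\omega,\theta})\,1_{\{0\}}\big\| .$$
It bounds the transition amplitudes of $e^{-itH}1_{\mathcal K}(H)$ uniformly in time. A frequency is *Diophantine* if $\|k\cdot\omega\|\ge a|k|^{-\tau}$ for some $a>0$, $\tau\ge b$ and all $k\in\mathbb Z^b\setminus\{0\}$.

### Previous results

**Fixed phase.** Bourgain and Goldstein [BG] proved localization for almost every $\omega$ for scalar Schrödinger operators with positive exponent. Block operators at large coupling were treated by Bourgain–Jitomirskaya [BJ], who also obtained non-averaged dynamical localization, and by Klein [K]. Han and Schlag [HS, Theorem 1.1] proved the general block theorem: *if $\det B$ never vanishes and $L_d\ge\gamma>0$ for all $E$ and $\omega$, then $H_{\omega,0}$ has Anderson localization for almost every $\omega$.*

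**Exceptional frequencies.** For scalar operators with $b=1$, Goldstein and Schlag [GS2, GS3] eliminate resonances outside a zero-dimensional subset of a strong Diophantine class. The complement of that class has dimension one. For $b\ge2$, the estimates of [BG, GSV] are stated in terms of Lebesgue measure.

**Averaged dynamics.** Exponential decay of $\int Q\,d\theta$ is known for the almost Mathieu operator [JK, JKL] and for related models accessible through duality [GYZ]. Jitomirskaya and Krüger [JK] asked for such decay for other quasi-periodic operators with positive Lyapunov exponent.

**Fixed frequency.** For scalar analytic potentials on $\mathbb T$, localization at each Diophantine frequency and almost every phase was recently proved at perturbatively large coupling [CSZ, LWYZ]. For blocks, [HS] proves it under symmetry and acceleration assumptions.

### New results

**Theorem A.** *For every $\theta\in\mathbb T^b$ there is $\Omega_\theta\subset\mathbb T^b$ with $\dim_H\Omega_\theta\le b-1$ such that $H_{\omega,\theta}$ is localized for every $\omega\notin\Omega_\theta$. For these $\omega$ and each compact $\mathcal K\subset\Sigma_+(\omega)$, there are $C,\xi>0$ with $Q_{\mathcal K}(\theta,n)\le Ce^{-|n|^\xi}$.*

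**Theorem B.** *There is $\Omega\subset\mathbb T^b$ with $\dim_H\Omega\le b-1$ such that the following hold for every $\omega\notin\Omega$ and every compact $\mathcal K\subset\Sigma_+(\omega)$.*

1. *$H_{\omega,\theta}$ is localized for all $\theta$ outside a set of Hausdorff dimension at most $b-1$.*
2. *There are $C,\xi>0$ with $\int Q_{\mathcal K}(\theta,n)\,d\theta\le Ce^{-|n|^\xi}$.*
3. *If $b=1$, there are $C,c>0$ with $\int Q_{\mathcal K}(\theta,n)\,d\theta\le Ce^{-c|n|}$.*

**Theorem C.** *For every Diophantine $\omega_0\in\mathbb T$ there are $2\times2$ trigonometric polynomials $B$ and $V=V^*$ such that $\det B$ never vanishes, $L_2(\omega,E)\ge1$ for all $\omega$ and $E$, and $H_{\omega_0,\theta}$ has no eigenvalues for any $\theta$.*

Theorem A contains [HS, Theorem 1.1]. To our knowledge, the dimension bounds for $b\ge2$ and parts (2) and (3) of Theorem B are new even for general analytic scalar Schrödinger operators. Part (3) answers the question of [JK] for analytic one-frequency operators, outside a zero-dimensional set of frequencies. We do not determine the optimal rate $c$.

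Theorem C shows that localization at every Diophantine frequency and almost every phase is false in the block class. It also shows that $b-1$ is optimal for $\Omega_\theta$ and $\Omega$. Indeed, regard its coefficients as functions of the first coordinate of $\mathbb T^b$. Localization then fails at every phase for all $\omega\in\{\omega_0\}\times\mathbb T^{b-1}$, and almost every point of this subtorus is Diophantine.

We follow the Bourgain–Goldstein strategy of large deviations and elimination of double resonances, with three additions:

- A covering version of their steep-planes lemma, applied after the phase has been eliminated, gives the dimension bounds and Theorem B(2).
- An exterior-algebra inequality replaces the determinant estimates of [HS].
- Local resultants with boundedly many zeros give Theorem B(3).

**Notation.** We write $e(x)=e^{2\pi ix}$, and $\{x\}\in[0,1)^b$ for the fractional part. The $\ell^2$ norm on $J\subset\mathbb Z$ is $\|u\|_J$, and $H_\Lambda$ is the Dirichlet restriction to an interval $\Lambda$. Positive constants $C,c$ may change from line to line.

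Non-Diophantine frequencies form a set of dimension at most $b-1$. Indeed, for every $\tau$ they lie in infinitely many slabs $\{\|k\cdot\omega\|<|k|^{-\tau}\}$. Covering these by cubes of side $|k|^{-\tau-1}$ gives the bound $b-1+(b+1)/(\tau+1)$. We include these frequencies in all exceptional sets.

## 2. Steep planes and Hausdorff dimension

A semi-algebraic set has *complexity at most $D$*, where $D\ge2$, if it is a Boolean combination of sign conditions on at most $D$ real polynomials of degree at most $D$. We use the following facts in bounded ambient dimension; see [BPR], [YC] and [B, Chapter 9].

**(S1)** A fixed first-order formula applied to sets of complexity $D$ produces a set of complexity at most $D^C$. A set of complexity $D$ has at most $D^C$ connected components.

**(S2)** If $X\subset[0,1]^b$ has complexity $D$ and $0<r<1$, at most $D^Cr^{1-b}$ cubes of the grid of side $r$ meet $\partial X$. Hence $X$ is covered by $r^{-b}\operatorname{mes}X+D^Cr^{1-b}$ such cubes. If $X$ contains no cube of side $r$, it is covered by $D^Cr^{1-b}$ of them, and $\operatorname{mes}X\le D^Cr$.

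**(S3)** If $X\subset[0,1]^b$ and the graph of $f:X\to[-1,1]$ has complexity $D$, then $f$ is $C^1$ on an open set of full measure in $X$, and $\int_X|\nabla f|\le D^C$.

The integral bound follows from (S1): on each coordinate line, each value is taken with nonzero derivative at most $D^C$ times.

The next lemma is a covering version of [B, Lemma 9.9]. Its proof needs no Yomdin–Gromov parametrization.

**Lemma 2.1.** *Let $S_N\subset[0,1]^b\times[0,1]^b$ have complexity at most $N^{C_0}$. There is a set $\Omega$ with $\dim_H\Omega\le b-1$ and the following property. Suppose $\omega\notin\Omega$ and*
$$\operatorname{mes}\{t:(\omega,t)\in S_N\}\le e^{-(\log N)^2}\quad\text{for all large }N. \tag{2.1}$$
*Then there is an integer $A\ge2$ such that $(\omega,\{n\omega\})\notin S_N$ whenever $N$ is large and $N^A\le|n|\le N^{2A}$.*

*Proof.* Put $\eta=e^{-(\log N)^2/(2b)}$ and $r=\eta^{1/(2b)}$. Delete from $S_N$ all fibers over $\omega$ that contain a cube of side $\eta$, and let $S$ be the closure of what remains. Fibers satisfying (2.1) are not deleted. By (S1) and (S2), $S$ has complexity at most $N^C$ and measure at most $N^C\eta$.

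Fix $A\ge2$, let $N$ be large, and put $K=N^A$. The exponents $C$ below do not depend on $A$. Define
$$W_{n,k}=\{\omega:(\omega,n\omega-k)\in S\},\qquad W_N^A=\bigcup_{K\le|n|\le K^2,\ k\in\mathbb Z^b}W_{n,k}.$$
At most $CK^{2b+2}$ of the $W_{n,k}$ are nonempty. So the points within distance $r$ of some $\partial W_{n,k}$ are covered by $N^CK^{2b+2}r^{1-b}$ cubes of side $r$.

Every other point of $W_N^A$ lies in the set $X$ of those $\omega$ for which there exist $y\in[0,1]^b$ and a real $s$ with $K\le|s|\le K^2$ such that
$$(\omega+h,\ y+sh)\in S\quad\text{for all }|h|\le r.$$
We claim that $\operatorname{mes}X\le N^C/K$.

For $\omega\in X$ the admissible pairs $(y,s)$ form a compact set. Let $(y(\omega),s(\omega))$ be its lexicographically least element. By (S1), $X$ and the graphs of these functions have complexity at most $N^C$. Since $|rs|\le1$, (S3) gives an open set $X'\subset X$ with $\operatorname{mes}(X\setminus X')\le N^C/K$ on which $y,s$ are $C^1$ and $\|Dy\|+r|\nabla s|<K/2$.

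The map $\Phi(\omega,h)=(\omega+h,\ y(\omega)+s(\omega)h)$ sends $X'\times\{|h|<r\}$ into $S$. Its Jacobian there is
$$\big|\det\big(sI-Dy-h(\nabla s)^T\big)\big|\ge(K/2)^b\ge1 .$$
Preimages in this domain are isolated points of a semi-algebraic fiber of $\Phi$, so each point has at most $N^C$ of them. The area formula gives $r^b\operatorname{mes}X'\le N^C\eta$. Thus $\operatorname{mes}X'\le N^C\eta^{1/2}\le1/K$, which proves the claim.

By (S2), $X$ is covered by $N^{C_1}K^{b-1}$ cubes of side $1/K$. For the resulting cover of $W_N^A$,
$$\sum(\text{side})^{b-1+\epsilon}\le N^{C_1-A\epsilon}+N^CK^{2b+2}r^\epsilon .$$
This is summable in $N$ if $\epsilon=(C_1+2)/A$. Hence $\Omega=\bigcap_{A\ge2}\limsup_NW_N^A$ has dimension at most $b-1$, and it has the required property. ∎

## 3. Large deviations

In Sections 3 and 4, $\omega$ is a fixed Diophantine frequency. No uniformity in $\omega$ will be needed. The estimates in this section are variants of those in [BG, GS1, DK]. We include proofs because we need singular cocycles, arbitrary Diophantine exponents, and exponential bounds for $b=1$.

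Write $\mathbb T^b_h=\{z:\max_j|\operatorname{Im}z_j|<h\}$ and $\mathcal S_Ku=K^{-1}\sum_{j=0}^{K-1}u(\cdot+j\omega)$.

**Lemma 3.1.** *There is $\sigma\in(0,1]$, with $\sigma=1$ if $b=1$, such that the following holds. Let $u\le C_0$ be plurisubharmonic on $\mathbb T^b_h$, with $\langle u\rangle:=\int_{\mathbb T^b}u\ge-C_0$. Then for $\epsilon>0$ and $K\ge K_0$,*
$$\operatorname{mes}\{x\in\mathbb T^b:|\mathcal S_Ku(x)-\langle u\rangle|>\epsilon\}\le e^{-cK^\sigma}.$$
*Here $c$ and $K_0$ depend only on $\omega,h,C_0,\epsilon$.*

*Proof.* The function $\varphi(y)=\int u(x+iy)\,dx$ is convex, with $\varphi\le C_0$ and $\varphi(0)\ge-C_0$. So it is bounded and locally Lipschitz, and $u$ is bounded in $L^1$. By the Riesz representation, the Riesz mass of $u$ and $\|\nabla u\|_{L^1}$ are bounded on $\mathbb T^b_{h/2}$.

Comparing $u$ with its Fejér mean of order $R$ in $x$, we obtain for $w=\mathcal S_Ku$
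$$\|w-\varphi\|_{L^1(\mathbb T^b_{h/2})}\le C(R^{-1/2}+R^{b+\tau}/K).$$
For suitable $R$ this is at most $C\rho^{2b+1}$, where $\rho=K^{-\alpha}$ and $\alpha=\alpha(b,\tau)\in(0,1)$. Consequently the mean of $w$ over any polydisc of radius $\rho$ centered in $\mathbb T^b_{2\rho}$ is $\langle u\rangle+O(\rho)$. Thus $w\le\langle u\rangle+C\rho$ on $\mathbb T^b_{2\rho}$, and each such polydisc contains a point where $w\ge\langle u\rangle-C\rho$.

Cartan's estimate, applied one variable at a time, says the following. If $v\le0$ is plurisubharmonic on $\{|z_j|<2\}$ and $v\ge-m$ somewhere in $\{|z_j|\le1\}$, then $v\ge-t^bm$ on $[-1,1]^b$ outside measure $Ce^{-ct}$. Rescaling and summing over cubes bounds the required measure by $C\exp(-c(\epsilon/\rho)^{1/b})$.

Now let $b=1$ and $\mu=\Delta w/2\pi$. The Diophantine condition gives $\mu(D(x,t))\le C(K^{-1}+t^{1/\tau})$ for small $t$. Put $r=K^{-\tau}$ and
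$$P(x)=\int\log^+\frac r{|x-\zeta|}\,d\mu(\zeta).$$
The mean of $w$ on the circle of radius $\rho$ about $x$ is at least $\langle u\rangle-C\rho$. Jensen's formula therefore gives
$$\langle u\rangle-w(x)\le C\rho+\mu(D(x,\rho))\log(\rho/r)+P(x)=o(1)+P(x).$$
On an interval $J$ of length $2r$, only mass at most $C_1/K$ contributes to $P$. By convexity of the exponential,
$$\int_Je^{KP/(2C_1)}\,dx\le\sup_\zeta\int_J\max\big(1,(r/|x-\zeta|)^{1/2}\big)\,dx\le C|J|.$$
Chebyshev's inequality gives the result with $\sigma=1$. ∎

**Lemma 3.2.** *Let $f\not\equiv0$ be bounded and holomorphic on $\mathbb T^b_h$. Consider matrix functions $T$ of a fixed size such that $|\det T|=1$ almost everywhere on $\mathbb T^b$, and $fT$ is holomorphic and bounded by $C_0$ on $\mathbb T^b_h$. For each $\epsilon>0$ and large $N$, uniformly in $T$, the function $N^{-1}\log\|T_N\|$ is within $\epsilon$ of its mean outside a set of measure at most $e^{-cN^\sigma}$. These functions are uniformly bounded in $L^2$.*

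*Proof.* Let $\beta=\log|f|\in L^2$ and $g=C(C-\beta)$, with $C$ so large that $g\ge|\beta|+\log\|T^{\pm1}\|$. This gives the $L^2$ bound. The function $u=N^{-1}\log\|T_N\|+\mathcal S_N\beta$ satisfies the hypotheses of Lemma 3.1, and
$$|u(x+\omega)-u(x)|\le N^{-1}\big(g(x)+g(x+N\omega)\big).$$
Lemma 3.1 for $\beta$ then gives $|u-\mathcal S_Ku|\le CK/N$ outside measure $2e^{-cK^\sigma}$. Take $K=\lfloor\epsilon'N\rfloor$ with $\epsilon'\ll\epsilon$, and apply Lemma 3.1 to $\mathcal S_Ku$ and $\mathcal S_N\beta$. ∎

Lemma 3.2 applies to $\wedge^kM$ with $f=(\det B)^k$, uniformly for bounded $E$.

We also use the avalanche principle ([GS1]; see [S, DK] for general matrix size). Suppose invertible matrices $g_0,\dots,g_{m-1}$ satisfy $\sigma_1(g_j)/\sigma_2(g_j)\ge\mu$ and $\|g_{j+1}g_j\|\ge\mu^{-1/4}\|g_{j+1}\|\|g_j\|$, where $\sigma_i$ are singular values and $\mu\ge Cm^2$. Then
$$\Big|\log\|g_{m-1}\cdots g_0\|+\sum_{j=1}^{m-2}\log\|g_j\|-\sum_{j=0}^{m-2}\log\|g_{j+1}g_j\|\Big|\le Cm\mu^{-1/2}.$$

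**Lemma 3.3.** *Let $E_0\in\Sigma_+(\omega)$ and $\epsilon>0$. For all $E$ near $E_0$ and all large $N$, uniformly,*
$$|L^d_N(E)-L^d(E_0)|\le4\epsilon,\qquad L_N^{d-1}(E)\le L^{d-1}(E_0)+\epsilon .$$

*Proof.* The upper bounds $L^k_N(E)\le L^k(E_0)+\epsilon$ follow from subadditivity and continuity of each $L^k_m$ in $E$.

For the lower bound, write $\ell_n=L^d_n(E)$, $L=L^d(E_0)$ and $\lambda=L_d(E_0)$, and assume $\epsilon<\lambda/60$. Suppose $n$ is large and $\ell_{2n}\ge L-4\epsilon$. By symplecticity, the ratio of the first two singular values of $\wedge^dM_n$ is $\|\wedge^dM_n\|^2/\|\wedge^{d-1}M_n\|^2$. By Lemma 3.2, the matrices $\wedge^dM_n(x+jn\omega)$, $0\le j<2n$, therefore satisfy the avalanche hypotheses with $\mu=e^{\lambda n}$, outside measure $Cne^{-cn^\sigma}$. Integrating, and using the $L^2$ bound on the exceptional set, gives
$$|\ell_N-(2\ell_{2n}-\ell_n)|\le C/n\qquad(N=n^2,\ 2n^2).$$

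Choose $n_0$ large. Then shrink the neighborhood of $E_0$ so that $\ell_{2n_0}\ge L-\epsilon$, and hence $2\ell_{2n_0}-\ell_{n_0}\ge L-3\epsilon$. With $n_{j+1}=n_j^2$, induction shows that both $2\ell_{2n_j}-\ell_{n_j}$ and $\ell_{2n_j}$ are at least $L-3\epsilon-3C\sum_{i<j}n_i^{-1}\ge L-4\epsilon$. So $L^d_N(E)\ge L^d(E)\ge L-4\epsilon$. ∎

## 4. Regular sites

**Lemma 4.1.** *For invertible $2d\times2d$ matrices $P,Q$ and any vector $v$,*
$$|v|\,\|\wedge^d(PQ)\|\le|Pv|\,\|\wedge^{d-1}P\|\,\|\wedge^dQ\|+|Q^{-1}v|\,\|\wedge^dP\|\,\|\wedge^{d+1}Q\|.$$

*Proof.* Assume $|v|=1$ and let $a_v=v\wedge\cdot$. Then $a_va_v^*+a_v^*a_v=1$. Inserting this between $\wedge^dP$ and $\wedge^dQ$ gives
$$\wedge^d(PQ)=a_{Pv}(\wedge^{d-1}P)\,a_v^*(\wedge^dQ)+(\wedge^dP)\,a_v^*(\wedge^{d+1}Q)\,a_{Q^{-1}v}.$$
Now use $\|a_w\|\le|w|$. ∎

Given $\gamma,\Gamma>0$, let $\chi_N(\omega,x,E)$ be the least $\chi$ such that all sequences $u$ satisfy
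$$\|u\|^2_{\{-1,0\}}\le\chi\Big(e^{-2\gamma N}\|u\|^2_{[-N-1,N+1]}+e^{2\Gamma N}\|(H_{\omega,x}-E)u\|^2_{[-N,N]}\Big). \tag{4.1}$$
A site $m$ is *$N$-regular* for $(\omega,\theta,E)$ if $\chi_N(\omega,\theta+m\omega,E)\le9$. We record three immediate properties.

**(R1)** If $m$ is $N$-regular and $Hu=Eu$ on $[m-N,m+N]$, then $\|u\|_{\{m-1,m\}}\le3e^{-\gamma N}\|u\|_{[m-N-1,m+N+1]}$.

**(R2)** If $N$ is large and $u\in\ell^2$ is supported on $N$-regular sites, then $\|u\|\le e^{2\Gamma N}\|(H-E)u\|$. To see this, sum (4.1) over the support.

**(R3)** Perturbing $H-E$ in (4.1) by at most $e^{-(\gamma+\Gamma)N}$ in norm changes $\chi_N$ by at most a factor $3$.

We also need polynomial approximations. Truncating Fourier and then Taylor series, approximate $B(x+j\omega)$ and $V(x+j\omega)$ within $e^{-N^2}/3$ by polynomials in $(\omega,x)\in[0,1]^b\times[0,2]^b$ of degree at most $(N+|j|)^C$, keeping $V$ Hermitian. A tilde marks objects defined with these approximations.

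For large $N$, $\tilde\chi_N$ and $\chi_N$ agree within a factor $3$. The condition $\tilde\chi_N\le3$ says that a Hermitian matrix of size $O(N)$ with polynomial entries is nonnegative. This is a sign condition on the coefficients of its characteristic polynomial, so it has complexity at most $N^C$ in $(\omega,x,E)$.

**Proposition 4.2.** *Let $0<\gamma<L_d(\omega,E_0)$. There are a compact interval $I$ with $E_0$ in its interior, constants $\Gamma,c>0$, and $p\in\mathbb N$ such that the following hold for large $N$, all $E\in I$ and all $\theta$.*

1. *$\operatorname{mes}\{x:\chi_N(\omega,x,E)>1\}\le e^{-cN^\sigma}$.*
2. *Any $N^p$ consecutive sites include an $N$-regular one.*
3. *If $b=1$, any interval of length at most $e^{c'N}$ contains at most $CN$ sites that are not $N$-regular, for some constants $C,c'>0$.*

*Proof.* Put $P=M_N(x)$, $Q=M_N(x-N\omega)$ and $\Delta(x)=\prod_{|j|\le N}\det B(x+j\omega)$. Evaluate the Lyapunov exponents at $E_0$, and fix $\epsilon<(L_d-\gamma)/20$. By Section 3 and the Łojasiewicz inequality for $\det B$, outside measure $e^{-cN^\sigma}$ we have
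$$|\det B(x)|\ge e^{-\epsilon N},\qquad|\Delta(x)|\ge e^{-C_1N}, \tag{4.2}$$
$$\|\wedge^d(PQ)\|\ge e^{2N(L^d-\epsilon)},\qquad\|\wedge^kP\|,\ \|\wedge^kQ\|\le e^{N(L^k+\epsilon)}\quad(k=d-1,d). \tag{4.3}$$
Symplecticity gives $\|\wedge^{d+1}Q\|=\|\wedge^{d-1}Q\|$. So Lemma 4.1 yields
$$|v|\le e^{-N(L_d-4\epsilon)}\big(|Pv|+|Q^{-1}v|\big).$$

For any sequence $u$, the vectors $\Psi_j=(B_ju_j,u_{j-1})$ satisfy
$$\Psi_{j+1}=M(x+j\omega)\Psi_j+\big(((H-E)u)_j,0\big).$$
Since $1\le\|M^{\pm1}\|\le C/|\det B|$, (4.2) bounds all partial products and their inverses by $e^{CN}$. Hence
$$|\Psi_N-P\Psi_0|+|\Psi_{-N}-Q^{-1}\Psi_0|\le e^{CN}\|(H-E)u\|_{[-N,N]}.$$
Also $\|u\|_{\{-1,0\}}\le Ce^{\epsilon N}|\Psi_0|$ and $|\Psi_{\pm N}|\le C\|u\|_{[-N-1,N+1]}$. Taking $v=\Psi_0$ proves (1).

By (1), the set $\{x\in[0,1]^b:\tilde\chi_N\le3\}$ has measure at least $1/2$. By (S2) it contains a cube of side $N^{-C}$, on which $\chi_N\le9$. By the Erdős–Turán–Koksma inequality, every orbit segment of a suitable polynomial length $N^p$ meets this cube. This proves (2).

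For (3), use Hilbert–Schmidt norms in (4.3), which only affects constants. Square all the inequalities, and multiply those in (4.3) by $|\Delta|^{2d}$. Each becomes $F\ge0$, where $F$ is real on $\mathbb T$ and extends holomorphically to a fixed strip with bound $e^{CN}$.

For any fixed $C'$, Fourier truncation gives a real trigonometric polynomial $\hat F$ of degree $O(N)$ with $F\le\hat F\le F+e^{-C'N}$. If $C'$ is large, the system $\hat F\ge0$ implies (4.2) and (4.3) with $2\epsilon$ and $2C_1$. These still give $\chi_N\le1$, after increasing $\Gamma$. So $\{\chi_N>1\}$ lies in $O(N)$ arcs of total length at most $e^{-cN}$. For small $c'$, an orbit segment of length at most $e^{c'N}$ visits each arc at most once. ∎

Put $q=3p+1$ and
$$\mathcal E_N(\omega,\theta)=\bigcup_{\text{intervals }\Lambda\subset[-N^q,N^q]}\operatorname{spec}H_\Lambda .$$

**Lemma 4.3.** *For large $N$, uniformly in $\theta$ and $E\in I$, the following holds. Let $\Lambda_0\ni0$ be a finite or infinite interval, and let $u$ solve $H_{\Lambda_0}u=Eu$, extended by zero. If $\|u\|_{[-N,N]}>e^{-N^2}\|u\|_{[-N^q,N^q]}$, then $\operatorname{dist}(E,\mathcal E_N)\le e^{-N^2}$.*

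*Proof.* Let $L=N^3$. If $\Lambda_0\supset[0,N^q]$, choose an $L$-regular site $m\in(2L,2L+L^p]$ and cut between $m-1$ and $m$. Otherwise keep the right endpoint of $\Lambda_0$. Do the same on the left. The resulting interval $\Lambda\subset[-N^q,N^q]$ contains $\Lambda_0\cap[-N,N]$. By (R1),
$$\|(H_\Lambda-E)1_\Lambda u\|\le Ce^{-\gamma N^3}\|u\|_{[-N^q,N^q]}\le e^{-N^2}\|1_\Lambda u\|.\qquad∎$$

## 5. Proofs of Theorems A, B(1) and B(2)

A *type* is a tuple $(I,\gamma,\Gamma,c,\sigma,p)$ of rational data, with $\sigma=1$ if $b=1$. A Diophantine frequency *has this type* if the conclusions of Proposition 4.2 hold with these data.

There are countably many types. For Diophantine $\omega$ and rational $0<\gamma<L_d(\omega,E_0)$, the frequency $\omega$ has a type with this $\gamma$ and with $E_0\in\operatorname{int}I$. A compact $\mathcal K\subset\Sigma_+(\omega)$ is covered by finitely many compact intervals $I_0$, each in the interior of such an $I$. Countable unions preserve our dimension bounds, and $Q_{\mathcal K}$ is monotone and subadditive in $\mathcal K$.

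It therefore suffices to fix one type, consider frequencies of that type, and prove decay at rate $\gamma$ for $E\in I$ and the correlator bounds for $I_0\subset\operatorname{int}I$.

Call $(\theta,n)$ *$N$-resonant* if there is $E\in I$ with $\operatorname{dist}(E,\mathcal E_N(\omega,\theta))\le e^{-N^2}$ for which $n$ is not $N$-regular.

**Proposition 5.1.**

*(a) Fix $\theta$. For all $\omega$ of the given type outside a set of dimension at most $b-1$, there is $A\ge2$ such that*
$$(\theta,n)\text{ is not }N\text{-resonant when }N\text{ is large and }N^A\le|n|\le N^{2A}. \tag{5.1}$$

*(b) For all $\omega$ of the given type outside a set of dimension at most $b-1$, there are $A\ge2$ and $c_1>0$ such that, for large $N$,*
$$\operatorname{mes}\{\theta:(\theta,n)\text{ is }N\text{-resonant}\}\le e^{-c_1N^\sigma}\qquad(N^A\le|n|\le N^{2A}). \tag{5.2}$$
*Moreover, (5.1) then holds for all $\theta$ outside a set of dimension at most $b-1$.*

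*Proof.* Let $\mathcal T_N\subset[0,1]^{3b}$ consist of all $(\omega,\theta,t)$ for which some $E\in I$ satisfies
$$\operatorname{dist}(E,\tilde{\mathcal E}_N(\omega,\theta))\le2e^{-N^2},\qquad\tilde\chi_N(\omega,\theta+t,E)>3 .$$
By (S1), $\mathcal T_N$ has complexity at most $N^C$. If $(\theta,n)$ is $N$-resonant, then $(\omega,\theta,\{n\omega\})\in\mathcal T_N$.

For fixed $(\omega,\theta)$, the admissible energies lie in at most $N^C$ subintervals of $I$ of length at most $4e^{-N^2}$. Choose one energy $E'$ in each. By (R3), membership in $\mathcal T_N$ forces $\chi_N(\omega,\theta+t,E')>1$ for one of them. So for $\omega$ of the given type and every $\theta$,
$$\operatorname{mes}\{t:(\omega,\theta,t)\in\mathcal T_N\}\le N^Ce^{-cN^\sigma}. \tag{5.3}$$
Part (a) is now Lemma 2.1 applied to the slice of $\mathcal T_N$ at $\theta$.

For (b), put $\rho_N=e^{-cN^\sigma/(2b)}$ and
$$S_N=\big\{(\omega,t):\{\theta:(\omega,\theta,t)\in\mathcal T_N\}\text{ contains a cube of side }\rho_N\big\}.$$
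This set has complexity at most $N^C$. By (5.3) and Fubini, its fiber over a frequency of the given type has measure at most $N^Ce^{-cN^\sigma/2}$.

Apply Lemma 2.1. For non-exceptional $\omega$, large $N$ and $N^A\le|n|\le N^{2A}$, the set $\{\theta:(\omega,\theta,\{n\omega\})\in\mathcal T_N\}$ contains no cube of side $\rho_N$. By (S2) it is covered by $N^C\rho_N^{1-b}$ such cubes. This gives (5.2). The last assertion follows because $\sum_NN^{2A+C}\rho_N^\epsilon<\infty$ for every $\epsilon>0$. ∎

**Decay of solutions.** Assume (5.1), and let $u\ne0$ be a polynomially bounded solution with $E\in I$. Lemma 4.3 applies for all large $N$. Hence every site with $N^A\le|m|\le N^{2A}$ is $N$-regular, and at these sites
$$|u_m|\le3\sqrt{2N+3}\;e^{-\gamma N}\max_{|j-m|\le N+1}|u_j| .$$
For large $|n|$, take $N=\lfloor|n|^{2/(3A)}\rfloor$ and iterate this inequality $\lfloor(|n|-N^A)/(N+1)\rfloor$ times, starting from $n$. All sites encountered satisfy $N^A\le|m|\le2|n|\le N^{2A}$. The result is $|u_n|\le e^{-(\gamma-o(1))|n|}$. This proves localization in Theorems A and B(1).

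**Correlators.** Suppose the spectrum in $I$ is pure point. Let $(u^k)$ be an orthonormal eigenbasis for the energies in $I_0$. Then
$$Q_{I_0}(\theta,n)\le\sum_k|u^k_0||u^k_n|,\qquad\sum_k|u_m^k|^2\le d\quad\text{for each }m.$$
Consequently, for an interval $J$ containing $0$ and $n$,
$$\min(|u^k_0|,|u^k_n|)\le\epsilon\|u^k\|_J\ \text{ for all }k\quad\Longrightarrow\quad Q_{I_0}(\theta,n)\le\epsilon d|J|. \tag{5.4}$$

Take $N=\lfloor|n|^{1/A}\rfloor$ and $J=[-|n|-N^q,|n|+N^q]$. If $(\theta,n)$ is not $N$-resonant, Lemma 4.3 and (R1) give the hypothesis of (5.4) with $\epsilon=3e^{-\gamma N}$. With (5.1), this completes the proof of Theorem A. With (5.2) and $Q\le1$, it proves Theorem B(2). ∎

## 6. One frequency: proof of Theorem B(3)

Let $b=1$, and let $\omega$ be of the given type and satisfy (5.2), now with $\sigma=1$. Section 5 gives decay $\exp(-c|n|^{1/A})$. To improve it, we show that double resonances are locally described by a holomorphic function with boundedly many zeros. Local resultants go back to [GS2]. Linear counts are used to bound the number of resonant regions in [HSY].

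### 6.1. Eigenvalue clusters are bounded

**Lemma 6.1.** *There is $\kappa$ such that, for large $n$, all $\theta$, all $E\in I$ and all intervals with $|\Lambda|\le n$, the matrix $H_\Lambda$ has at most $\kappa$ eigenvalues within $e^{-(\log n)^3}$ of $E$, counted with multiplicity.*

*Proof.* Let $L=\lfloor(\log n)^2\rfloor$. By Proposition 4.2(3), at most $CL$ sites of $\Lambda$ are not $L$-regular.

Let $Z$ be a finite nonempty set containing the real zeros of $\det B$, so that $\|B(x)^{-1}\|\le C\operatorname{dist}(x,Z)^{-C}$. Call the bond $(j-1,j)$ *weak* if $\operatorname{dist}(\theta+j\omega,Z)<n^{-\tau-1}$. By the Diophantine condition, $\Lambda$ contains at most $|Z|$ weak bonds.

In any interval $J$, at most $C(1+|J|e^{-t/\tau})$ indices satisfy $\operatorname{dist}(\theta+j\omega,Z)<e^{-t}$. If $J\subset\Lambda$ has no weak bond, integration over $0\le t\le(\tau+1)\log n$ gives
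$$\sum_{\{j-1,j\}\subset J}\log(2+\|B_j^{-1}\|)\le C(|J|+\log n).$$
Solving the recursion in both directions from any pair $\{m-1,m\}\subset J$, we obtain
$$\|u\|_J\le e^{C_2(|J|+\log n)}\big(\|u\|_{\{m-1,m\}}+\|(H_\Lambda-E)u\|\big). \tag{6.1}$$

Cut $\Lambda$ into intervals of length $\lfloor\gamma L/(2C_2)\rfloor$, the last possibly shorter, and cut further at the weak bonds. Call a piece *anchored* if it contains a pair $\{m-1,m\}$ with $m$ $L$-regular and $[m-L,m+L]\subset\Lambda$.

At most $2|Z|+1$ pieces are short. In an unanchored piece of full length, all sites but one are non-regular or within $L$ of an endpoint of $\Lambda$. So the number of unanchored pieces is bounded by a constant $\kappa_0$.

Suppose the spectral subspace in question has dimension greater than $\kappa=2d\kappa_0$. It then contains a unit vector $u$ vanishing at the first two sites of every unanchored piece, or at its only site. We have $\|(H_\Lambda-E)u\|\le e^{-(\log n)^3}$. At each anchoring pair, regularity gives $\|u\|_{\{m-1,m\}}\le6e^{-\gamma L}$. By (6.1), $\|u\|_J\le n^Ce^{-\gamma L/2}$ on every piece. Summing over the pieces contradicts $\|u\|=1$. ∎

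### 6.2. Local resultants

By covariance and taking adjoints, $\int Q_{I_0}(\theta,-n)\,d\theta=\int Q_{I_0}(\theta,n)\,d\theta$. So let $n$ be large and positive. Put
$$N=\lfloor(n/2)^{1/A}\rfloor,\qquad\rho=e^{-c_1N/5}.$$
Then $(\log n)^3\ll\log(1/\rho)=o(n)$. Consider intervals
$$0\in\Lambda\subset[-n/4,n/4],\qquad n\in\Lambda'\subset[3n/4,5n/4]. \tag{6.2}$$
On $\ell^2(\Lambda',\mathbb C^d)$ define
$$\mathcal A(\theta,E)=1_{\Lambda'}(H_{\omega,\theta}-E)^21_{\Lambda'}.$$
We compress the square of the full operator so that Dirichlet edge states do not produce small eigenvalues. The matrix $\mathcal A$ extends holomorphically in $(\theta,E)$, with derivatives bounded independently of $n$. For real arguments, denote its eigenvalues by $0\le a_1\le a_2\le\cdots$.

**Step 1: a lower bound at most phases.** Let $Y$ be the set of $\theta$ for which $(\theta+m\omega,m'-m)$ is $N$-resonant for some $|m|\le n/4$ and $|m'-n|\le n/4$. By (5.2), $\operatorname{mes}Y\le n^2\rho^5<\rho^4/2$. We claim that
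$$\theta\notin Y,\quad E\in I\cap\operatorname{spec}H_\Lambda(\theta)\quad\Longrightarrow\quad a_1(\theta,E)\ge e^{-4\Gamma N}\ge\rho^C. \tag{6.3}$$
Indeed, a unit eigenvector has $|u_m|\ge n^{-1/2}$ at some $m\in\Lambda$. Lemma 4.3, centered at $m$, gives $\operatorname{dist}(E,\mathcal E_N(\omega,\theta+m\omega))\le e^{-N^2}$. All sites of $\Lambda'$ are therefore $N$-regular, and (R2) applies.

Choose $\rho^4$-dense sets of phases $\theta_*\in\mathbb T\setminus Y$ and energies $E_*\in I_0$, each with $O(\rho^{-4})$ points. Fix $\theta_*,E_*,\Lambda,\Lambda'$ for the next two steps.

**Step 2: a normalized determinant.** For complex $\theta,E$ with $|\theta-\theta_*|,|E-E_*|\le\rho^2$, set
$$F(\theta,E)=\det\big[(\mathcal A(\theta_*,E_*)+\rho)^{-1}\mathcal A(\theta,E)\big].$$
The matrix in brackets has norm at most $1+C\rho$, so $|F|\le2$.

Write $a_i^*=a_i(\theta_*,E_*)$. For real arguments, $F=\prod_ia_i/(a_i^*+\rho)$ and $|a_i-a_i^*|\le C\rho^2$, so every factor is at most $1$. Since $\mathcal A\ge(H_{\Lambda'}-E)^2$, Lemma 6.1 gives $a_i^*\ge\rho^{1/2}$ for $i>\kappa$. Each factor with $i>\kappa$ is then at least $1-2\rho^{1/2}$, and their product is at least $1/2$. Hence, for real arguments,
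$$\tfrac12(a_1/C)^\kappa\le F\le a_1/\rho . \tag{6.4}$$

**Step 3: the resultant.** Choose a circle $\mathcal C$ about $E_*$, with radius in $[\rho^2/2,\rho^2)$, at distance at least $\rho^2/(Cn)$ from $\operatorname{spec}H_\Lambda(\theta_*)$. Since $H_\Lambda(\theta_*)$ is self-adjoint, $\mathcal C$ stays in the resolvent set of $H_\Lambda(\theta)$ for complex $|\theta-\theta_*|\le\rho^3$.

Let $E_j(\theta)$ be the eigenvalues inside $\mathcal C$, with multiplicity. Their number is constant, and is at most $\kappa$ by Lemma 6.1. Define
$$R(\theta)=\prod_jF(\theta,E_j(\theta)).$$
The power sums $\sum_jF(\theta,E_j(\theta))^k$ are contour integrals over $\mathcal C$, so $R$ is holomorphic on $D(\theta_*,\rho^3)$. We have $|R|\le2^\kappa$. By (6.3) and (6.4), $|R(\theta_*)|\ge\rho^C$.

By Jensen's formula, the number $\nu$ of zeros $z_i$ of $R$ in $D(\theta_*,\rho^{7/2})$ satisfies
$$\nu\log\rho^{-1/2}\le\log(2^\kappa\rho^{-C}).$$
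Thus $\nu$ is bounded independently of $n$. Dividing by the Blaschke product of these zeros in that disc and applying Harnack's inequality gives
$$|R(\theta)|\ge\rho^C\prod_{i\le\nu}|\theta-z_i|\qquad(|\theta-\theta_*|\le\rho^4).$$
Since $\log(1/\rho)=o(n)$, for each $c_2>0$ there is $c_3>0$ such that, for large $n$,
$$\operatorname{mes}\{\theta\in\mathbb R:|\theta-\theta_*|\le\rho^4,\ |R(\theta)|\le e^{-c_2n}\}\le e^{-c_3n}. \tag{6.5}$$

**Step 4: conclusion.** Let $J=[-n,2n]$ and $L=\lfloor\delta n\rfloor$. By Proposition 4.2(3), we can fix $0<\delta<1/10$ so that, for all $\theta$ and $E\in I$, fewer than $n/10$ sites of $J$ are not $L$-regular.

Suppose $H_{\omega,\theta}$ has an eigenfunction $u$ with energy $E\in I_0$ and
$$\min(|u_0|,|u_n|)>e^{-\gamma L/2}\|u\|_J. \tag{6.6}$$
Choose $\Lambda,\Lambda'$ as in (6.2), each of the form $[m_1,m_2-1]$ with $m_1,m_2$ $L$-regular. By (R1) and (6.6),
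$$\|(H-E)1_\Lambda u\|\le Ce^{-\gamma L/2}\|1_\Lambda u\|,$$
and likewise for $\Lambda'$. So $H_\Lambda(\theta)$ has an eigenvalue $E'$ with $|E'-E|\le Ce^{-\gamma L/2}$, and $a_1(\theta,E')\le Ce^{-\gamma L}$.

Choose $\theta_*$ and $E_*$ within $\rho^4$ of $\theta$ and $E$. Then $E'$ lies inside $\mathcal C$, and (6.4) gives
$$|R(\theta)|\le C\rho^{-1}e^{-\gamma L}\le e^{-\gamma\delta n/2}.$$
There are at most $Cn^4\rho^{-8}=e^{o(n)}$ choices of $(\theta_*,E_*,\Lambda,\Lambda')$. By (6.5), the phases for which (6.6) can occur lie in a set of measure at most $e^{-cn}$. For almost every other phase, (5.4) gives $Q_{I_0}(\theta,n)\le Cne^{-\gamma L/2}$. This proves Theorem B(3). ∎

## 7. Proof of Theorem C

The example is the real part of a quantum walk in an electric field (cf. [CW]), whose spectral type does not depend on the phase. The construction is motivated by Eliasson's generic non-reducibility of cocycles in compact groups [E]. The use of simplicity of eigenvalues follows an idea of Puig [P].

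Fix a sufficiently small absolute constant $s>0$, and let $r=\sqrt{1-s^2}$. Write $u_n=(p_n,q_n)$. Define a unitary $W$ as follows. Apply the rotation
$$(\alpha,\beta)\mapsto(\alpha',\beta')=(r\alpha-s\beta,\ s\alpha+r\beta) \tag{7.1}$$
first to each pair $(p_n,q_n)$, obtaining $(p_n',q_n')$, and then to each pair $(q'_n,p'_{n+1})$. Explicitly, $(Wu)_n=W_{-1}u_{n-1}+W_0u_n+W_1u_{n+1}$, where
$$W_{-1}=s\begin{pmatrix}s&r\\0&0\end{pmatrix},\qquad W_0=r\begin{pmatrix}r&-s\\s&r\end{pmatrix},\qquad W_1=s\begin{pmatrix}0&0\\-r&s\end{pmatrix}.$$

For a parameter $\phi\in\mathbb T$, let $D(x)=\operatorname{diag}(e(x+\phi),e(x-\phi))$ and $(U_\phi u)_n=D(n\omega_0)(Wu)_n$. Set
$$B(x)=D(x-\omega_0)W_1+W_{-1}^*D(x)^*,\qquad V(x)=D(x)W_0+W_0^*D(x)^*.$$
Then
$$H_{\omega_0,\theta}=e(\theta)U_\phi+e(-\theta)U_\phi^* .$$
This is an at most two-to-one function of the unitary $U_\phi$. If $U_\phi$ has no eigenvalues, neither does $H_{\omega_0,\theta}$, for any $\theta$. We verify the hypotheses for every $\phi$, and then show that $U_\phi$ has no eigenvalues for Baire-generic $\phi$.

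### 7.1. Invertibility and positivity

The matrix $B$ is triangular, with $|\det B|=s^4$, $\|B\|\le2s$ and $\|B^{-1}\|\le2s^{-3}$. For any $\omega$, the upper left block of $M_N$ has determinant of modulus
$$|\det(E-H_{[0,N-1]})|\Big/\prod_{j=0}^{N-1}|\det B_j|.$$
Hence $\|\wedge^2M_N\|\ge s^{-4N}|\det(E-H_{[0,N-1]})|$.

Write $H_{[0,N-1]}=e(\theta)X+e(-\theta)X^*$. The diagonal blocks of $X$ are $r$ times unitaries, and its blocks adjacent to the diagonal have norm $s$. Therefore $|\det X|\ge(r-2s)^{2N}\ge4^{-N}$. Herman's subharmonicity argument, applied to $z\mapsto\det(zE-z^2X-X^*)$, gives
$$\int\log|\det(E-H_{[0,N-1]})|\,d\theta\ge-N\log4 .$$
Using also $\|H\|\le3$, we obtain
$$L^2\ge4\log(1/s)+2\log\max(\tfrac12,|E|-3),\qquad L^1\le\log\big(C(1+|E|)s^{-3}\big).$$
So $L_2\ge\log(1/s)-C\ge1$ for all $\omega$ and $E$. From now on $\omega=\omega_0$.

### 7.2. A dense set of forbidden eigenvalues

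Relation (7.1) is equivalent to $(\beta,\beta')^T=G(\alpha,\alpha')^T$, where
$$G=\frac1s\begin{pmatrix}r&-1\\1&-r\end{pmatrix},\qquad\det G=1 .$$
Apply this to both rotations. If $U_\phi u=e(-\theta)u$, the vectors $v_n=(p_n,p_n')^T$ determine $u$ and satisfy $v_{n+1}=T(\theta+n\omega,\phi)v_n$, where
$$T(x,\phi)=-\begin{pmatrix}e(x+\omega+\phi)&0\\0&1\end{pmatrix}G\begin{pmatrix}e(\phi-x)&0\\0&1\end{pmatrix}G .$$
Since $|\det T|=1$, two independent solutions cannot both decay. Thus all eigenvalues of $U_\phi$ are simple.

Let $\mathsf J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$, and define antiunitary maps by $(\Theta_ku)_n=\mathsf J\,\overline{u_{k-n}}$. The identities $\mathsf JW_j\mathsf J^{-1}=W_{-j}$ and $\mathsf J\,\overline{D(-x)}\,\mathsf J^{-1}=D(x)$ give
$$U_\phi\Theta_k=e(k\omega)\Theta_kU_\phi,\qquad\Theta_k^2=-1.$$
If $U_\phi u=zu$ with $u\ne0$ and $z^2=e(k\omega)$, then $\Theta_ku$ is another eigenvector for $z$. It is independent of $u$ because $\Theta_k^2=-1$. This contradicts simplicity. Therefore
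$$\text{every eigenvalue }z\text{ of }U_\phi\text{ satisfies }z^2\notin e(\mathbb Z\omega). \tag{7.2}$$

### 7.3. Eigenvalues cannot stay fixed

**Lemma 7.1.** *For each $z$, the set of $\phi$ for which $z$ is an eigenvalue of $U_\phi$ has measure zero.*

*Proof.* Put $\lambda=\log(4/s^2)$, so that $\|T^{\pm1}\|\le e^\lambda$. Define
$$\delta_n(x,\phi)=1-\frac{\log\|T_n(x,\phi)\|}{\lambda n}\in[0,1],\qquad m_n=\sup_x\operatorname{mes}\{\phi:\delta_n(x,\phi)>\tfrac14\}.$$
Lemma 4.1 with $d=1$ shows that every solution at phase $x$ satisfies
$$e^{\lambda n(1-2\delta_{2n}(x-n\omega,\phi))}|v_0|\le|v_n|+|v_{-n}|. \tag{7.3}$$
So if $e(-\theta)$ is an eigenvalue, then $\delta_{2n}(\theta-n\omega,\phi)>1/4$ for all large $n$. By Fatou's lemma, it suffices to prove $\liminf m_{2n}=0$.

*Step 1: an estimate in $\phi$.* The matrix $T_n$ is a polynomial of degree at most $2n$ in $e(\phi)$. The constant term of its $(2,2)$ entry has modulus $(r/s)^{2n}\ge e^{7\lambda n/8}$. Hence the open set $\{\phi:\delta_n>1/8\}$ is not the whole circle, and on each of its components $J$ we have $\sup_J\|T_n\|=e^{7\lambda n/8}$.

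The Turán–Nazarov inequality [N] states that
$$\sup_J|f|\le(C|J|/|Y|)^m\sup_Y|f|$$
for a polynomial $f$ of degree at most $m$ in $e(\phi)$ and a set $Y\subset J$ of positive measure, with $C$ absolute. Apply it to the matrix elements $\langle w,T_nv\rangle$, with $Y=J\cap\{\delta_n>1/4\}$, and sum over $J$. This gives
$$\operatorname{mes}\{\phi:\delta_n>\tfrac14\}\le Ce^{-\lambda/16}\operatorname{mes}\{\phi:\delta_n>\tfrac18\}. \tag{7.4}$$

*Step 2: an estimate along orbits.* Let $R=4000$, let $\ell$ be large, and put $\delta^{(j)}=\delta_{2\ell}(x+j\ell\omega,\phi)$ for $0\le j\le R-2$. We claim that, for all $x$ and $\phi$, at most $400$ of these numbers exceed $1/50$.

As a Laurent polynomial in $e(x)$, the $(1,1)$ entry of $T_n$ has leading coefficient of modulus $s^{-2n}$. By subharmonicity, $\int\delta_n\,dx\le(\log4)/\lambda<1/200$. By Lemma 3.2, the set $\{x:\delta_{2\ell}>1/100\}$ has measure at most $e^{-c\ell}$, uniformly in $\phi$.

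This set consists of at most $4\ell$ arcs, because $\|T_{2\ell}\|^2+\|T_{2\ell}\|^{-2}=\|T_{2\ell}\|_{\mathrm{HS}}^2$ is a trigonometric polynomial of degree at most $4\ell$. Since $\omega$ is Diophantine, an orbit segment of length $R\ell$ visits it at most $4\ell$ times. But $|\delta_{2\ell}(x+\omega,\phi)-\delta_{2\ell}(x,\phi)|\le1/\ell$, so each $j$ with $\delta^{(j)}>1/50$ accounts for at least $\ell/100$ visits. This proves the claim.

*Step 3: the recursion.* Suppose all $\delta^{(j)}\le1/4$. By Step 2, $\sum_j\delta^{(j)}\le R/50+100$. Put $w_j=T_{j\ell}(x,\phi)w_0$, choosing $w_0$ so that $|w_1|\ge|w_0|=1$. Induction with (7.3) gives
$$|w_{j+2}|\ge\tfrac12e^{\lambda\ell(1-2\delta^{(j)})}|w_{j+1}|\ge|w_{j+1}|.$$
Consequently
$$\delta_{R\ell}(x,\phi)\le\frac{201}R+\frac1{25}+\frac{\log2}{\lambda\ell}<\frac18 .$$
Thus $\delta_{R\ell}>1/8$ forces some $\delta^{(j)}>1/4$. With (7.4), and since $s$ is small,
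$$m_{R\ell}\le CRe^{-\lambda/16}m_{2\ell}\le\tfrac12m_{2\ell}.$$
Iteration gives $\liminf m_{2n}=0$. ∎

### 7.4. The category argument

Let $(f_i)$ be dense in the unit sphere of $\ell^2(\mathbb Z,\mathbb C^2)$. Let $\mathcal F_i$ be the set of $\phi$ for which $U_\phi$ has an eigenvector in the closed ball of radius $1/4$ about $f_i$. This ball is weakly compact and excludes $0$, and $U_\phi$ is norm-continuous in $\phi$. So $\mathcal F_i$ is closed.

Suppose $\mathcal F_i$ contains an interval. For $\phi$ in it, choose such an eigenvector $u_\phi$, with eigenvalue $z_\phi$. Then $|\langle u_{\phi'},u_\phi\rangle|\ge7/16$, and unitarity gives
$$(z_\phi-z_{\phi'})\langle u_{\phi'},u_\phi\rangle=\langle u_{\phi'},(U_\phi-U_{\phi'})u_\phi\rangle .$$
Thus $z_\phi$ is continuous. By (7.2) it avoids a dense subset of the circle, so it is constant. This contradicts Lemma 7.1.

Every $\mathcal F_i$ is therefore nowhere dense. By Baire's theorem some $\phi$ lies in none of them. For this $\phi$, the operator $U_\phi$ has no eigenvalues, and Theorem C follows. ∎
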